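\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{conjecture}[lemma]{Conjecture}
\numberwithin{equation}{section}

\title[A lower bound for dynamical degrees]{The Silverman--Call lower bound for dynamical degrees, and degree growth in semigroups of rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjecture of J. H. Silverman and G. S. Call that the dynamical degree of a dominant rational self-map $f$ of $\mathbb{P}^d$ is at least $\gamma_d\min_{0\leq k<d}\deg(f^{k+1})/\deg(f^k)$, where $\gamma_d>0$ depends only on $d$. Our inequality holds on every projective variety, in every characteristic, and for families of maps as well as for single maps. It is obtained by carrying the argument behind I. D. Morris's lower bound for the matrix pressure from Euclidean norms over to nef and big divisor classes. By the same method we show that for a family of maps of bounded degree with joint growth rate $\varrho$, all compositions of length $n$ have degree $O(n^{2d-2}\varrho^n)$, and that $\varrho$ satisfies a Berger--Wang formula. In particular, a finitely generated group of birational maps either contains an element of dynamical degree greater than one or has degree growth $O(n^{2d-2})$. This exponent is optimal.
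\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be an irreducible projective variety of dimension $d\geq 2$ over an algebraically closed field, and let $H$ be a nef and big divisor class on $X$. The \emph{degree} and the (first) \emph{dynamical degree} of a dominant rational map $f\colon X\dashrightarrow X$ are the quantities
\[\deg_H f:=\frac{(f^*H\cdot H^{d-1})}{(H^d)},\qquad \lambda(f):=\lim_{n\to\infty}\left(\deg_H f^n\right)^{\frac1n},\]
where intersection numbers are computed on the graph. The limit exists and is independent of $H$, see \cite{DiSi05,Da20}. If $H$ is the hyperplane class of $\mathbb{P}^d$ then $\deg_H f$ is the degree $\deg f$ of the coprime forms which define $f$.

Degrees are submultiplicative up to a constant, so each iterate of $f$ supplies an upper bound for $\lambda(f)$. Lower bounds are much harder to obtain, because the forms defining $f^n$ may acquire a common factor for the first time when $n$ is very large. Nor can the problem be reduced to the action of an integer matrix, since $\lambda(f)$ may be transcendental \cite{BeDiJo20}. J. H. Silverman and G. S. Call \cite[Conjecture 8]{SiCa18} proposed that the first $d$ iterates nevertheless limit all later cancellation:
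\begin{conjecture}[Silverman--Call]\label{co:sc}
For each $d$ there is a constant $\gamma_d>0$ such that every dominant rational map $f\colon\mathbb{P}^d\dashrightarrow\mathbb{P}^d$ satisfies
\[\lambda(f)\geq\gamma_d\min_{0\leq k<d}\frac{\deg f^{k+1}}{\deg f^k}.\]
\end{conjecture}
The case $d=1$ is trivial. The case $d=2$ is due to J. Xie \cite{Xi15,Xi24}, and Silverman and Call proved the conjecture for monomial maps. For general maps in higher dimensions, N.-B. Dang and C. Favre \cite{DaFa21} found the asymptotics of $\deg_Hf^n$ under a spectral gap hypothesis. Xie \cite{Xi24} obtained lower bounds in terms of mixed degrees of sufficiently high iterates, and used them to settle a different conjecture from \cite{SiCa18}, on semi-continuity. Most recently F. Hu \cite{Hu26}, extending work with C. Jiang \cite{HuJi26}, proved that $\lambda(f)^{-n}\deg_Hf^n$ grows at most polynomially. As far as we know, Conjecture \ref{co:sc} has remained open for every $d\geq3$.

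Lower bounds of this kind are known for products of matrices. Building on J. Bochi's inequality for the joint spectral radius \cite{Bo03}, I. D. Morris \cite{Mo16} showed that for $d\times d$ real matrices $A_1,\ldots,A_N$ and $s>0$,
\begin{equation}\label{eq:morris}\sum_{i_1,\ldots,i_d=1}^N\|A_{i_1}\cdots A_{i_d}\|^s\leq K(d,s)\,e^{\mathbf{M}}\left(\sum_{i=1}^N\|A_i\|^s\right)^{d-1}.\end{equation}
Here the pressure $\mathbf{M}$ is the exponential growth rate of the corresponding sums over products of length $n$. Rational maps also act linearly, on the divisor classes of all birational models of $X$, but that space is infinite-dimensional and \eqref{eq:morris} does not apply to it. We will show that the \emph{proof} of \eqref{eq:morris} can be carried out there, with $\dim X$ in place of the size of the matrices.

As in \cite{Mo16} we treat many maps at once. Fix $p\in[1,\infty]$ and let $\mathsf{S}=(f_i)_{i\in I}$ be a nonempty family of dominant rational self-maps of $X$. We call $\mathsf{S}$ \emph{admissible} if $I$ is finite, or if $p=\infty$ and $\sup_i\deg_Hf_i<\infty$. For a word $w=i_1\cdots i_n\in I^n$ put $|w|:=n$ and $f_w:=f_{i_n}\circ\cdots\circ f_{i_1}$, the empty word giving the identity. Writing $\|\cdot\|_p$ for the $\ell^p$ norm of a family of numbers, we define
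\[Z_n:=\left\|\left(\deg_Hf_w\right)_{w\in I^n}\right\|_p,\qquad\varrho_p(\mathsf{S}):=\lim_{n\to\infty}Z_n^{\frac1n}.\]
We check in \S\ref{se:main} that this limit exists, is at least $1$, and does not depend on $H$. For finite $p$ the number $p\log\varrho_p(\mathsf{S})$ is the analogue of the pressure, while $\varrho_\infty(\mathsf{S})$ is the analogue of the joint spectral radius. If $\mathsf{S}$ consists of one map $f$ then $\varrho_p(\mathsf{S})=\lambda(f)$ for every $p$. Our main result is the following.
\begin{theorem}\label{th:main}
Let $p\in[1,\infty]$ and let $\mathsf{S}$ be an admissible family of dominant rational self-maps of $X$. Then
\begin{equation}\label{eq:main}Z_d\leq\max_{0\leq j<d}\left(C_d\,\varrho_p(\mathsf{S})\right)^{d-j}Z_j,\end{equation}
where $C_d:=(3d)^{3d+3}$. In particular Conjecture \ref{co:sc} is true with $\gamma_d=1/C_d$.
\end{theorem}
The second assertion follows at once from the first. Indeed, if $r$ denotes $\min_{0\leq k<d}Z_{k+1}/Z_k$ then $Z_d\geq r^{d-j}Z_j$ for every $j<d$, and so \eqref{eq:main} forces $r\leq C_d\varrho_p(\mathsf{S})$.

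We have made no effort to optimise $C_d$, but the number of iterates cannot be reduced. For $m\geq 2$ the polynomial automorphism
\[f(x_1,\ldots,x_d):=\left(x_1+x_2^m,\ldots,x_{d-1}+x_d^m,x_d\right)\]
satisfies $\deg f^k=m^k$ for $k\leq d-1$. All of its iterates have degree at most $m^{d-1}$, so $\lambda(f)=1$.

\section{Applications and extensions of Theorem \ref{th:main}}

\subsection{Degree growth in semigroups}
For a bounded set of $d\times d$ matrices with joint spectral radius $\varrho>0$, products of length $n$ have norm $O(n^{d-1}\varrho^n)$. This classical fact is proved by putting the matrices into block triangular form. No such normal form exists for rational maps, but the divisor classes which we construct in proving Theorem \ref{th:main} provide a substitute.
\begin{theorem}\label{th:growth}
Let $p\in[1,\infty]$ and let $\mathsf{S}$ be admissible. Then there is a constant $C>0$ such that for all $n\geq1$
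\[d^{-1}\varrho_p(\mathsf{S})^n\leq Z_n\leq Cn^{2d-2}\varrho_p(\mathsf{S})^n.\]
\end{theorem}
For a single map polynomial bounds are due to Hu \cite{Hu26}, who also treats the higher degrees and meromorphic maps of K\"ahler manifolds, and we claim no novelty in that case. The content of Theorem \ref{th:growth} is that such a bound holds simultaneously for all compositions of maps which need not commute.

The exponent is optimal in every dimension. Let $X$ be the $d^{\mathrm{th}}$ power of an elliptic curve with the product polarisation, and let $f$ be induced by a unipotent Jordan block $J$ of size $d$. Then $d\cdot\deg_Hf^n$ is the sum of the squares of the entries of $J^n$, which has order $n^{2d-2}$.

\subsection{A Berger--Wang formula}
M. A. Berger and Y. Wang \cite{BeWa92} proved that the joint spectral radius of a bounded set of matrices is determined by the spectral radii of the individual products. The same is true of rational maps:
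\begin{theorem}\label{th:bw}
Let $\mathsf{S}=(f_i)_{i\in I}$ be a nonempty family of dominant rational self-maps of $X$ with bounded degrees. Then
\[\varrho_\infty(\mathsf{S})=\sup_{n\geq1}\sup_{w\in I^n}\lambda(f_w)^{\frac1n}.\]
\end{theorem}
Birational maps of a surface act isometrically on an infinite-dimensional hyperbolic space \cite{BoFaJo08,Ca11}, and for isometries of hyperbolic spaces the formula was established by E. Oreg\'on-Reyes \cite{Or18} and by E. Breuillard and K. Fujiwara \cite{BrFu21}. That approach is special to dimension two.

The growth of the largest degree in a ball of a finitely generated group of birational maps has been studied by C. Urech \cite{Ur18}. Theorems \ref{th:growth} and \ref{th:bw} immediately show that this growth is never intermediate between polynomial and exponential, and that exponential growth is always witnessed by a single element:
\begin{corollary}\label{cr:dichotomy}
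Let $\Gamma$ be a semigroup generated by finitely many dominant rational self-maps of $X$. Then either $\lambda(g)>1$ for some $g\in\Gamma$, or the largest degree of a composition of at most $n$ generators is $O(n^{2d-2})$.
\end{corollary}

\subsection{Computation and semi-continuity}
Morris used \eqref{eq:morris} to show that the pressure is continuous and can be computed to any given accuracy. We record the corresponding statements for $\mathbb{P}^d$. Throughout the article we write $K_d:=12d^2(2d^2)^d$.
\begin{theorem}\label{th:rate}
Let $H$ be the hyperplane class of $X=\mathbb{P}^d$ and let $p\in[1,\infty]$.
\begin{enumerate}[(i)]
\item For every admissible family $\mathsf{S}$ and every $m\geq0$,
\[0\leq\frac{\log Z_{d^m}}{d^m}-\log\varrho_p(\mathsf{S})\leq\left(1-\frac1d\right)^m\left(\log Z_1+m\log K_d\right).\]
\item Let $T$ be a variety, and let $\mathsf{S}_\tau=(f_{1,\tau},\ldots,f_{N,\tau})$ be given by forms whose coefficients are regular functions of $\tau\in T$. If every $f_{i,\tau}$ is a dominant rational map, then $\tau\mapsto\varrho_p(\mathsf{S}_\tau)$ is lower semi-continuous in the Zariski topology.
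\end{enumerate}
\end{theorem}
For a single map, computability and lower semi-continuity of all the dynamical degrees were proved by Xie \cite{Xi24}. Besides applying to several maps, (i) specifies in advance how long the compositions must be to achieve a given accuracy, in terms of $d$ and $Z_1$ alone.

\subsection{Plan of the proofs}
Morris's proof of \eqref{eq:morris} has two parts. First, a weighted sum over all products gives a nearly extremal norm, an idea going back to \cite{RoSt60}, and John's theorem replaces this norm by a Euclidean one at a cost depending only on $d$ and $s$. Second, a lemma modelled on one of Bochi's shows that in a product of $d$ matrices, one factor may be measured in the new norm, however distorted that norm may be.

In our setting nef and big classes take the place of ellipsoids. The first part becomes Proposition \ref{pr:extremal}, in which John's ellipsoid is replaced by a class of nearly maximal self-intersection. The second becomes Lemma \ref{le:product}, in which simultaneous diagonalisation is replaced by log-concavity of intersection numbers. The resulting inequality has a constant which is independent of the polarisation, and Theorem \ref{th:main} follows on applying it to a polarisation built from the words of length less than $d$. All of this is done in \S\ref{se:main}. Theorems \ref{th:growth}, \ref{th:bw} and \ref{th:rate} are proved in \S\ref{se:growth}, \S\ref{se:bw} and \S\ref{se:rate} respectively.

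\section{Proof of Theorem \ref{th:main}}\label{se:main}

We first fix our conventions. A \emph{model} is a projective variety $X'$ with a birational morphism to $X$. Let $\mathcal{N}$ be the direct limit, under pull-back, of the real N\'eron--Severi spaces of all models. Its elements will be called \emph{classes}; any finitely many of them are defined on a common model.

Pull-back by a generically finite surjective morphism preserves and reflects the properties of being nef, big and pseudo-effective, and it multiplies intersection numbers by the degree of the morphism. These notions are therefore defined on $\mathcal{N}$. A dominant rational map $f\colon X\dashrightarrow X$ induces a linear map $f^*\colon\mathcal{N}\to\mathcal{N}$ which preserves the three properties and satisfies $(g\circ f)^*=f^*g^*$ and
\begin{equation}\label{eq:projection}(f^*D_1\cdots f^*D_d)=e(f)(D_1\cdots D_d),\end{equation}
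where $e(f)\geq1$ is the degree of the induced extension of function fields.

We call a class \emph{positive} if it is nef and big, and write $D\leq D'$ if $D'-D$ is pseudo-effective. Intersection numbers of positive classes are strictly positive, and are monotone in each factor with respect to $\leq$. A \emph{positive functional} is a linear map $\mathcal{N}\to\mathbb{R}$ which is non-negative on pseudo-effective classes. For a positive class $G$ an example is
\[r_G(D):=\frac{(D\cdot G^{d-1})}{(G^d)}.\]
We will use two standard theorems, for which we refer to \cite[\S1.6 and Theorem 2.2.15]{La04}, and to \cite{Cu15,Da20} for arbitrary characteristic.
\begin{itemize}
\item \emph{The Hodge index theorem.} If $\Omega$ is a product of $d-2$ nef classes, then the bilinear form $(D,D')\mapsto(D\cdot D'\cdot\Omega)$ has at most one positive eigenvalue on each finite-dimensional subspace of $\mathcal{N}$.
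\item \emph{Siu's inequality.} If $D$ is nef and $G$ is positive, then $D\leq d\cdot r_G(D)\,G$.
\end{itemize}

For a positive class $G$ put $\deg_Gf:=r_G(f^*G)$, and let $\|f\|_G$ be the least number $c$ such that $f^*G\leq cG$. Then $\|g\circ f\|_G\leq\|f\|_G\|g\|_G$. We have $\|f\|_G\geq1$ by \eqref{eq:projection}, and by Siu's inequality
\begin{equation}\label{eq:compare}\deg_Gf\leq\|f\|_G\leq d\cdot\deg_Gf.\end{equation}
From now on we fix $p$ and an admissible family $\mathsf{S}$. We write $w^*:=f_w^*$, so that $(uw)^*=u^*w^*$, and we put
\[\Delta_n(G):=\left\|\left(\|f_w\|_G\right)_{w\in I^n}\right\|_p.\]
Any two positive classes are each bounded by a multiple of the other, so changing $G$ alters $\Delta_n(G)$ by a factor which is bounded independently of $n$. The sequence $\Delta_n(G)$ is thus finite, and it is submultiplicative. In view of \eqref{eq:compare} the limit $\varrho:=\varrho_p(\mathsf{S})$ therefore exists, and for every positive class $G$
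\begin{equation}\label{eq:inf}1\leq\varrho=\lim_{n\to\infty}\Delta_n(G)^{\frac1n}=\inf_{n\geq1}\Delta_n(G)^{\frac1n}.\end{equation}

Our first task is to find polarisations for which this infimum is nearly attained at every $n$.
\begin{proposition}\label{pr:extremal}
For every $t>\varrho$ there exists a positive class $F$ such that $\Delta_n(F)\leq6d\,t^n$ for all $n\geq0$.
\end{proposition}
The proof rests on the following substitute for John's theorem.
\begin{lemma}\label{le:john}
Let $(D_w)_{w\in W}$ be a nonempty family of positive classes such that $D_w\leq a_wH$, where $\|(a_w)_{w\in W}\|_p<\infty$. Then there is a positive class $F$ such that:
\begin{enumerate}[(i)]
\item $\|(r_F(D_w))_{w\in W}\|_p\leq6$;
\item $\gamma(F)\leq\|(\gamma(D_w))_{w\in W}\|_p$ for every positive functional $\gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $p'$ be the exponent conjugate to $p$. Let $\mathcal{K}$ be the set of all finite sums $\sum c_wD_w$ with $c_w\geq0$ and $0<\|(c_w)\|_{p'}\leq1$. This is a convex set of positive classes. By H\"older's inequality each of its elements satisfies (ii) and is at most $\|(a_w)\|_pH$. Self-intersection numbers are therefore bounded on $\mathcal{K}$, and we may choose $F\in\mathcal{K}$ such that $2(F^d)\geq(D^d)$ for all $D\in\mathcal{K}$.

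Let $D\in\mathcal{K}$. Keeping only one term of the binomial expansion, we find that
\[2(F^d)\geq\left(\left(\tfrac{d-1}{d}F+\tfrac1dD\right)^d\right)\geq\left(\tfrac{d-1}{d}\right)^{d-1}(D\cdot F^{d-1})\geq\tfrac13(D\cdot F^{d-1}).\]
Hence $\sum c_wr_F(D_w)\leq6$ for all $(c_w)$ as above, and (i) follows by duality.
\end{proof}
\begin{proof}[Proof of Proposition \ref{pr:extremal}]
Let $W$ be the set of all finite words and put $D_w:=t^{-|w|}w^*H$. Since $\sum_nt^{-n}\Delta_n(H)$ converges, Lemma \ref{le:john} applies with $a_w=t^{-|w|}\|f_w\|_H$. Let $F$ be the resulting class. For $u\in I^n$, part (ii) of the lemma with $\gamma=t^{-n}r_F\circ u^*$ gives
\[t^{-n}\deg_Ff_u\leq\left\|\left(r_F(D_{uw})\right)_{w\in W}\right\|_p.\]
The words $uw$ with $u\in I^n$ and $w\in W$ are all distinct. Taking the $\ell^p$ norm over $u$ and using part (i) and \eqref{eq:compare}, we obtain $t^{-n}\Delta_n(F)\leq6d$.
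\end{proof}

We have no control over the position of $F$ relative to $H$, so we next need estimates which hold for every pair of positive classes $F,H$. Define $V_k:=(F^k\cdot H^{d-k})$ and
\[\sigma_k(F,H):=\frac{V_k}{V_{k-1}}\quad(1\leq k\leq d),\qquad q_k(D;F,H):=\frac{(D\cdot F^k\cdot H^{d-k-1})}{V_k}\quad(0\leq k<d),\]
and put $q_d:=0$. We omit $F$ and $H$ from the notation when they are understood. Each $q_k$ is a positive functional, and $q_0=r_H$. The Hodge index theorem gives $V_k^2\geq V_{k-1}V_{k+1}$, that is,
\[\sigma_1\geq\sigma_2\geq\cdots\geq\sigma_d.\]
It may help to think of the $\sigma_k$ as the squared semi-axes of an ellipsoid $F$, and of $q_k(D)$ as the squared length of $D$ modulo the $k$ longest axes.
\begin{lemma}\label{le:siu}
Let $1\leq k\leq d$, let $D$ and $G$ be positive classes, and let $\Theta$ and $\Omega$ be products of $k-1$ and of $d-k$ positive classes respectively. Then
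\[(D\cdot\Theta\cdot\Omega)(G^k\cdot\Omega)\leq k\,(D\cdot G^{k-1}\cdot\Omega)(G\cdot\Theta\cdot\Omega).\]
\end{lemma}
\begin{proof}
By continuity and homogeneity we may assume that all of the classes are very ample on a common model. By Bertini's theorem $\Omega$ is then represented by an irreducible subvariety $Y$ of dimension $k$. Apply Siu's inequality on $Y$ to the restrictions of $D$ and $G$, and intersect with $\Theta$.
\end{proof}
\begin{lemma}\label{le:split}
Let $D,F,H$ be positive classes with $D\leq aH$. Then for every $1\leq k\leq d$ and every $\varepsilon>0$,
\[D\leq d^2\left(\varepsilon a+q_k(D)\right)\left(H+\frac{F}{\varepsilon\sigma_k}\right).\]
\end{lemma}
\begin{proof}
Put $G:=H+F/(\varepsilon\sigma_k)$ and $\pi_i:=\binom{d}{i}V_i(\varepsilon\sigma_k)^{-i}/(G^d)$, so that $\sum_{i=0}^d\pi_i=1$. Expanding $G^{d-1}$ and using $\binom{d-1}{i}\leq\binom{d}{i}$, we obtain
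\[r_G(D)\leq\sum_{i=0}^{d-1}\pi_iq_i(D).\]
For $1\leq i\leq k$ we have
\[\frac{\pi_{i-1}}{\pi_i}=\frac{i}{d-i+1}\cdot\frac{\varepsilon\sigma_k}{\sigma_i}\leq d\varepsilon,\]
and hence $\sum_{i<k}\pi_i\leq d\varepsilon$. Since $q_i(D)\leq a$, the terms with $i<k$ contribute at most $d\varepsilon a$.

If $k\leq i<d$, apply Lemma \ref{le:siu} with $d-k$ in place of $k$, with $H$ in place of $G$, and with $\Omega=F^k$ and $\Theta=F^{i-k}\cdot H^{d-i-1}$. This gives $q_i(D)\leq(d-k)q_k(D)$. We conclude that $r_G(D)\leq d(\varepsilon a+q_k(D))$, and Siu's inequality completes the proof.
\end{proof}
We can now prove the counterpart of the product lemmas of \cite{Bo03,Mo16}.
\begin{lemma}\label{le:product}
Let $F,H$ be positive classes and let $g_1,\ldots,g_d$ be dominant rational self-maps of $X$. Then
\[\deg_H(g_d\circ\cdots\circ g_1)\leq\sum_{k=1}^d(2d^2)^k\|g_k\|_F\prod_{i\neq k}\|g_i\|_H.\]
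\end{lemma}
\begin{proof}
Write $\alpha_k:=\|g_k\|_H$ and $\varepsilon_k:=\|g_k\|_F/\alpha_k$. For $0\leq k\leq d$ put $D_k:=g_{k+1}^*\cdots g_d^*H$ and $a_k:=\alpha_{k+1}\cdots\alpha_d$, so that $D_k\leq a_kH$. Let $1\leq k\leq d$. Apply Lemma \ref{le:split} to $D_k$ with $\varepsilon=\varepsilon_k$, and pull the result back by $g_k$. Since $g_k^*H\leq\alpha_kH$ and $g_k^*F\leq\varepsilon_k\alpha_kF$, we obtain
\[D_{k-1}\leq d^2\alpha_k\left(\varepsilon_ka_k+q_k(D_k)\right)\left(H+\frac{F}{\sigma_k}\right).\]
Now $q_{k-1}(H)=1$ and $q_{k-1}(F)=\sigma_k$. The numbers $z_k:=q_k(D_k)/a_k$ therefore satisfy $z_{k-1}\leq2d^2(\varepsilon_k+z_k)$. As $z_d=0$ it follows that $z_0\leq\sum_{k=1}^d(2d^2)^k\varepsilon_k$, and multiplying by $a_0$ gives the lemma.
\end{proof}
These two ingredients yield the direct analogue of \eqref{eq:morris}.
\begin{proposition}\label{pr:morris}
For every positive class $G$ and every $n\geq1$,
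\[\Delta_{dn}(G)\leq K_d\,\varrho^n\,\Delta_n(G)^{d-1}.\]
\end{proposition}
\begin{proof}
The family $(f_w)_{w\in I^n}$ is admissible and has growth rate $\varrho^n$, so it suffices to treat $n=1$. Let $t>\varrho$ and let $F$ be given by Proposition \ref{pr:extremal}. Apply Lemma \ref{le:product}, with $G$ in place of $H$, to each word of length $d$ and take the $\ell^p$ norm over $I^d$. Using \eqref{eq:compare} we obtain
\[\Delta_d(G)\leq d\sum_{k=1}^d(2d^2)^k\Delta_1(F)\Delta_1(G)^{d-1}\leq d\cdot2(2d^2)^d\cdot6d\,t\cdot\Delta_1(G)^{d-1}.\]
Now let $t\to\varrho$.
\end{proof}
\begin{proof}[Proof of Theorem \ref{th:main}]
For a positive functional $\gamma$ put $N_j(\gamma):=\|(\gamma(w^*H))_{w\in I^j}\|_p$, so that $N_j(r_H)=Z_j$. Consider the set of all $t>0$ such that
\begin{equation}\label{eq:threshold}N_d(\gamma)\leq\max_{0\leq j<d}t^{d-j}N_j(\gamma)\quad\text{for every positive functional }\gamma.\end{equation}
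This set is nonempty because $N_d(\gamma)\leq\Delta_d(H)N_0(\gamma)$. It is bounded away from zero because $Z_d>0$, and it is closed. Let $t$ be its least element. It is enough to prove that $t\leq C_d\varrho$.

Put $D_w:=t^{-|w|}w^*H$ for every word $w$. Let $G$ be the positive class which Lemma \ref{le:john} associates to the family $(D_w)_{|w|<d}$. By part (i) of that lemma the numbers $r_G(D_w)$ with $|w|<d$ have $\ell^p$ norm at most $6$. By \eqref{eq:threshold} with $\gamma=r_G$, so do those with $|w|=d$. Part (ii), applied to the functionals $t^{-1}r_G\circ f_i^*$, now gives
\[t^{-1}\left\|\left(\deg_Gf_i\right)_{i\in I}\right\|_p\leq\left\|\left(r_G(D_w)\right)_{1\leq|w|\leq d}\right\|_p\leq12.\]
Thus $\Delta_1(G)\leq12d\,t$, and Proposition \ref{pr:morris} yields $\Delta_d(G)\leq K_d\varrho(12d\,t)^{d-1}$.

The class corresponding to the empty word is $H$, so $r_G(H)\leq6$ and Siu's inequality gives $H\leq6d\,G$. Hence $w^*H\leq6d\|f_w\|_GG$ for every word $w$. Using part (ii) once more, every positive functional $\gamma$ satisfies
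\[N_d(\gamma)\leq6d\,\Delta_d(G)\gamma(G)\leq6d\,\Delta_d(G)\sum_{j=0}^{d-1}t^{-j}N_j(\gamma)\leq\theta\max_{0\leq j<d}t^{d-j}N_j(\gamma),\]
where
\[\theta:=6d^2K_d(12d)^{d-1}\frac{\varrho}{t}=6d^3(24d^3)^d\frac{\varrho}{t}\leq\frac{C_d\varrho}{t}.\]
If $\theta<1$ then \eqref{eq:threshold} holds with $\theta^{1/d}t$ in place of $t$, contrary to minimality. Therefore $\theta\geq1$, and $t\leq C_d\varrho$ as required.
\end{proof}

\section{Proof of Theorem \ref{th:growth}}\label{se:growth}

The estimates of \S\ref{se:main} lose a constant factor at each letter, which is too much for words of unbounded length. We avoid this loss by means of Ptolemy's inequality. This inequality is known for Lorentzian forms (see e.g. \cite{BHKL25}) and was applied to degree growth in \cite{Hu26}. We include the short proof.
\begin{lemma}\label{le:ptolemy}
Let $D,E,A,A'$ be positive classes and let $\Omega$ be a product of $d-2$ positive classes. Then
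\[\left|\sqrt{\frac{(D\cdot A\cdot\Omega)}{(E\cdot A\cdot\Omega)}}-\sqrt{\frac{(D\cdot A'\cdot\Omega)}{(E\cdot A'\cdot\Omega)}}\right|^2\leq\frac{(D\cdot E\cdot\Omega)(A\cdot A'\cdot\Omega)}{(E\cdot A\cdot\Omega)(E\cdot A'\cdot\Omega)}.\]
\end{lemma}
\begin{proof}
Let $(m_{ij})$ be the Gram matrix of $D,E,A,A'$ for the form defined by $\Omega$. It has at most one positive eigenvalue. Replacing its diagonal entries by zero subtracts a positive definite matrix, so the new matrix also has at most one positive eigenvalue. Being nonzero and of trace zero it has exactly one, and so its determinant is at most zero.

Put $a:=\sqrt{m_{12}m_{34}}$, $b:=\sqrt{m_{13}m_{24}}$ and $c:=\sqrt{m_{14}m_{23}}$. The determinant equals
\[-(a+b+c)(-a+b+c)(a-b+c)(a+b-c).\]
Any two of the last three factors have positive sum, so if one of them were negative the determinant would be positive. Hence $|b-c|\leq a$, and dividing by $\sqrt{m_{23}m_{24}}$ gives the result.
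\end{proof}

\begin{proof}[Proof of Theorem \ref{th:growth}]
The lower bound is contained in \eqref{eq:compare} and \eqref{eq:inf}. For the upper bound we first note that Siu's inequality and \eqref{eq:projection} give
\begin{equation}\label{eq:reverse}G\leq d\,\frac{(G\cdot(f^*G)^{d-1})}{e(f)(G^d)}\,f^*G\leq d\,\|f\|_G^{d-1}f^*G\end{equation}
for every positive class $G$ and dominant rational map $f$. In particular there is $L\geq1$ such that $L^{-1}H\leq f_i^*H\leq LH$ for all $i\in I$.

Choose a sequence $t_\nu$ decreasing to $\varrho$, and let $F=F^{(\nu)}$ be the corresponding classes from Proposition \ref{pr:extremal}. We suppress the index $\nu$ and write $\sigma_k:=\sigma_k(F,H)$. After passing to a subsequence, each of the ratios $\sigma_k/\sigma_{k+1}$ either is bounded or tends to infinity with $\nu$. Let $k_1<\cdots<k_{b-1}$ be the indices for which it tends to infinity, and put $k_0:=0$ and $k_b:=d$. For $0\leq k\leq d$ and $n\geq1$ define
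\[Y_k(n):=\varrho^{-\frac n2}\limsup_{\nu\to\infty}\left\|\left(q_k(w^*H;F,H)\right)_{w\in I^n}\right\|_p^{\frac12}.\]
This is finite because $q_k(w^*H;F,H)\leq\|f_w\|_H$. We have $Y_d(n)=0$ and $Y_0(n)^2=\varrho^{-n}Z_n$.

Below, $C$ denotes constants which are independent of $n$, of $\nu$ and of the word under consideration. We claim that if $j<k$ are consecutive terms of the sequence $k_0,\ldots,k_b$, then
\begin{equation}\label{eq:claim}Y_j(n)\leq C\left(1+\sum_{m=1}^nY_k(m)\right).\end{equation}
Given this, descending induction on $a$ shows that $Y_{k_a}(n)\leq Cn^{b-1-a}$ for $0\leq a<b$. Since $b\leq d$, the case $a=0$ proves the theorem.

To prove the claim fix $w\in I^n$. For $0\leq l\leq n$ write $w=u_lw_l$ with $|u_l|=l$, and put
\[H_l:=u_l^*H,\qquad F_l:=u_l^*F,\qquad\beta_l:=\|f_{u_l}\|_F,\qquad D:=H_n=w^*H.\]
We will follow along the word the quantities
\[R_l:=\frac{(D\cdot F^{k-1}\cdot H_l^{d-k})}{(F^k\cdot H_l^{d-k})}.\]

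\emph{Step 1: the two ends of the word.} Lemma \ref{le:siu} with $G=F$, $\Omega=H^{d-k}$ and $\Theta=F^j\cdot H^{k-j-1}$ gives $q_j(D;F,H)\leq k\sigma_{j+1}R_0$. The ratio $\sigma_{j+1}/\sigma_k$ is bounded because $j$ and $k$ are consecutive, so
\begin{equation}\label{eq:start}q_j(D;F,H)\leq C\sigma_kR_0.\end{equation}
Next apply Lemma \ref{le:siu} with $H_l$ and $F_l$ in place of $D$ and $G$, and with $\Omega=H_l^{d-k}$ and $\Theta=F^{k-1}$. Since $F_l\leq\beta_lF$, this gives
\[\sigma_k(F_l,H_l)\leq k\,\frac{(F_l\cdot F^{k-1}\cdot H_l^{d-k})}{(F^{k-1}\cdot H_l^{d-k+1})}\leq k\beta_l\,\sigma_k(F,H_l).\]
By \eqref{eq:projection} the left-hand side equals $\sigma_k$. Hence
\begin{equation}\label{eq:sigma}\frac{\sigma_k}{\sigma_k(F,H_l)}\leq d\beta_l\qquad(0\leq l\leq n).\end{equation}
As $R_n=1/\sigma_k(F,H_n)$, we have in particular $\sigma_kR_n\leq d\beta_n$.

If $k=d$ then $R_0=R_n$, so $q_j(D;F,H)\leq C\beta_n$. Taking the $\ell^p$ norm over $w$ and using $\Delta_n(F)\leq6d\,t_\nu^n$ gives \eqref{eq:claim}. We assume from now on that $k<d$.

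\emph{Step 2: moving $H$.} We pass from $R_l$ to $R_{l+1}$ by replacing the $d-k$ factors $H_l$ by $H_{l+1}$ one at a time. To each replacement we apply Lemma \ref{le:ptolemy} with $E=F$, $A=H_l$, $A'=H_{l+1}$ and $\Omega$ of the form $F^{k-1}\cdot H_l^i\cdot H_{l+1}^{d-k-1-i}$. Since $L^{-1}H_l\leq H_{l+1}\leq LH_l$, we may replace $H_{l+1}$ by $H_l$ on the right-hand side of that lemma at the cost of a constant factor. Therefore
\[\left|\sqrt{R_l}-\sqrt{R_{l+1}}\right|^2\leq C\,\frac{(D\cdot F^k\cdot H_l^{d-k-1})(F^{k-1}\cdot H_l^{d-k+1})}{(F^k\cdot H_l^{d-k})^2}=C\,\frac{q_k(D;F,H_l)}{\sigma_k(F,H_l)}.\]
Taking square roots, summing over $l$, and using \eqref{eq:start} and \eqref{eq:sigma}, we arrive at
\begin{equation}\label{eq:telescope}\sqrt{q_j(D;F,H)}\leq C\sqrt{\beta_n}+C\sum_{l=0}^{n-1}\sqrt{\beta_l\,q_k(D;F,H_l)}.\end{equation}

\emph{Step 3: moving $F$.} In this step $n$ is fixed and $\nu\to\infty$. We pass from $q_k(D;F,H_l)$ to $q_k(D;F_l,H_l)$ by replacing the $k$ factors $F$ by $F_l$ one at a time. Here we apply Lemma \ref{le:ptolemy} with $E=H_l$, $A=F$, $A'=F_l$ and $\Omega$ of the form $F^i\cdot F_l^{k-1-i}\cdot H_l^{d-k-1}$.

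The classes $D$ and $H_l$ lie between $L^{-n}H$ and $L^nH$. Moreover $\beta_l\leq6d\,t_1^n$, so by \eqref{eq:reverse} the class $F_l$ lies between two positive multiples of $F$ whose coefficients do not depend on $\nu$ or $w$. In each application the right-hand side of Lemma \ref{le:ptolemy} is thus at most
\[C(n)\frac{V_{k-1}V_{k+1}}{V_k^2}=C(n)\frac{\sigma_{k+1}}{\sigma_k},\]
with $C(n)$ independent of $\nu$ and $w$. This tends to zero by the choice of $k$. Finally $q_k(D;F_l,H_l)=q_k(w_l^*H;F,H)$ by \eqref{eq:projection}. So \eqref{eq:telescope} becomes
\[\sqrt{q_j(w^*H;F,H)}\leq C\sqrt{\|f_w\|_F}+C\sum_{l=0}^{n-1}\sqrt{\|f_{u_l}\|_F\cdot q_k(w_l^*H;F,H)}+o(1)\]
as $\nu\to\infty$, uniformly in $w\in I^n$.

We now take the $\ell^{2p}$ norm over $w\in I^n$. The error term remains $o(1)$, because either $I$ is finite or $p=\infty$. The $l^{\mathrm{th}}$ summand is the product of a function of $u_l\in I^l$ and a function of $w_l\in I^{n-l}$, so its norm is the product of their norms. Since $\Delta_l(F)\leq6d\,t_\nu^l$, letting $\nu\to\infty$ gives
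\[\varrho^{\frac n2}Y_j(n)\leq C\varrho^{\frac n2}+C\sum_{l=0}^{n-1}\varrho^{\frac l2}\varrho^{\frac{n-l}2}Y_k(n-l),\]
which is \eqref{eq:claim}.
\end{proof}

\section{Proof of Theorem \ref{th:bw}}\label{se:bw}

In this section $p=\infty$. Clearly $\lambda(f_w)\leq\varrho^{|w|}$ for every word $w$, so only the reverse inequality needs proof. We will find a recurrent sequence along which the growth is maximal, and consider the largest number of directions which grow at the maximal rate. For matrices this device is used in \cite{Mo10}. The proof ends with a three-term recursive inequality of the kind employed by Xie \cite{Xi24}.

We first reduce to the case of finite $I$. Given $n$, choose $w\in I^{dn}$ with $\|f_w\|_H\geq\frac12\Delta_{dn}(H)$, and let $\mathsf{S}'$ be the finite subfamily indexed by the letters of $w$. Proposition \ref{pr:morris} applied to $\mathsf{S}'$ gives
\[\varrho_\infty(\mathsf{S}')\geq\left(\frac{\Delta_{dn}(H)}{2K_d\Delta_n(H)^{d-1}}\right)^{\frac1n},\]
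where the right-hand side refers to $\mathsf{S}$ and tends to $\varrho$ as $n\to\infty$. We may therefore assume that $I$ is finite.

Let $t_\nu$ decrease to $\varrho$ and let $F=F^{(\nu)}$ be given by Proposition \ref{pr:extremal}, rescaled so that $(F^d)=1$. Put $A_w:=\varrho^{-|w|}w^*$ and $B:=7d$. For each fixed word $w$ we have
\begin{equation}\label{eq:bounded}A_wF\leq BF\end{equation}
once $\nu$ is large enough. Passing to a diagonal subsequence, we may assume that the limits
\[\delta_k(w):=\lim_{\nu\to\infty}\left((A_wF)^k\cdot F^{d-k}\right)\]
exist for all words $w$ and all $1\leq k\leq d$.

By \eqref{eq:compare} and \eqref{eq:inf}, for every $n$ there is a word $w\in I^n$ with $\delta_1(w)\geq1/d$. Suppose that $u$ is a \emph{factor} of $w$, that is, a block of consecutive letters. Submultiplicativity, \eqref{eq:compare} and \eqref{eq:bounded} give $\delta_1(w)\leq dB^2\delta_1(u)$, and hence $\delta_1(u)\geq(dB)^{-2}$. By compactness, the set of sequences in $I^{\mathbb{N}}$ all of whose factors satisfy this last inequality is nonempty. It is closed and shift-invariant, so by Birkhoff's recurrence theorem it contains a sequence $\omega$ in which every factor occurs infinitely often.

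Let $k$ be the largest integer in $\{1,\ldots,d\}$ such that $\delta_k$ is bounded away from zero on the factors of $\omega$. Choose $\delta\in(0,1)$ such that $\delta_1(u)>\delta$ and $\delta_k(u)>\delta$ for all factors $u$ of $\omega$, and set
\[M:=\frac{2d^2B^d}{\delta},\qquad\varepsilon:=\frac{1}{4BM^2}.\]
If $k<d$, use the maximality of $k$ to choose a factor $u$ of $\omega$ with $\delta_{k+1}(u)<\varepsilon\delta B^{1-k}$. If $k=d$, let $u$ be any factor. There are arbitrarily long words $v$ such that $uvu$ is a factor of $\omega$. We will show that each of them satisfies
\begin{equation}\label{eq:closing}\lambda(f_{uv})\geq\frac{\varrho^{|uv|}}{2M}.\end{equation}
Since $M$ does not depend on $v$, this proves the theorem.

Fix such a word $v$, and put $P:=A_uF$ and $Q:=A_{uv}P=A_{uvu}F$. Now fix $\nu$ so large that \eqref{eq:bounded} holds for the words $u$, $v$, $vu$ and $uvu$, and that
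\[r_F(P)>\delta,\qquad(Q^k\cdot F^{d-k})>\delta,\qquad(P^{k+1}\cdot F^{d-k-1})<\varepsilon\delta B^{1-k},\]
the last condition being omitted if $k=d$. We have $P\leq BF$, $Q\leq BF$ and $Q=A_uA_{vu}F\leq BP$. It follows that
\[\sigma_k(Q,F)\geq\delta B^{1-k},\qquad q_k(P;Q,F)\leq\varepsilon B.\]
Lemma \ref{le:split}, with $(P,Q,F)$ in place of $(D,F,H)$ and with $a=B$, therefore gives
\begin{equation}\label{eq:threeterm}P\leq2d^2\varepsilon B\left(F+\frac{B^{k-1}}{\varepsilon\delta}Q\right)\leq M\left(\varepsilon F+A_{uv}P\right).\end{equation}

Put $x_m:=r_F(A_{uv}^mP)$ for $m\geq0$, and $x_{-1}:=1$. Since $A_{uv}F=A_uA_vF\leq BP$, we have $r_F(A_{uv}^mF)\leq Bx_{m-1}$ for all $m\geq0$. Applying the positive functional $r_F\circ A_{uv}^m$ to \eqref{eq:threeterm} yields
\[x_m\leq\frac{x_{m-1}}{4M}+Mx_{m+1}\qquad(m\geq0).\]
If $x_{m-1}\leq2Mx_m$ then this inequality implies $x_m\leq2Mx_{m+1}$. As $x_{-1}=1\leq2M\delta\leq2Mx_0$, induction shows that $x_m\geq(2M)^{-m-1}$ for all $m\geq 0$. On the other hand $P\leq BF$ gives $x_m\leq B\varrho^{-m|uv|}\deg_F(f_{uv}^m)$. Taking $m^{\mathrm{th}}$ roots and letting $m\to\infty$, we obtain \eqref{eq:closing}. \qed

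\section{Proof of Theorem \ref{th:rate}}\label{se:rate}

On a model which resolves a rational self-map $f$ of $\mathbb{P}^d$, the class $(\deg f)H-f^*H$ is represented by the effective divisor cut out by the base ideal of $f$. Together with \eqref{eq:compare} this shows that $\|f\|_H=\deg f$, so $\Delta_n(H)=Z_n$.

Put $a(n):=\log Z_n-n\log\varrho$. By \eqref{eq:inf} we have $a(n)\geq0$ and $a(1)\leq\log Z_1$. Proposition \ref{pr:morris} states that
\[a(dn)\leq(d-1)a(n)+\log K_d.\]
We iterate this inequality, as V. Kozyakin \cite{Ko09} did with Bochi's, to obtain
\[a(d^m)\leq(d-1)^ma(1)+\sum_{i=0}^{m-1}(d-1)^i\log K_d\leq(d-1)^m\left(\log Z_1+m\log K_d\right).\]
Division by $d^m$ gives (i).

For (ii), fix a word $w$. Composing the given forms represents $f_{w,\tau}$ by a nonzero tuple of forms of fixed degree whose coefficients are regular in $\tau$. For each $r$, the existence of a common factor of degree at least $r$ is a closed condition on such tuples. Hence $\deg f_{w,\tau}$ is lower semi-continuous in $\tau$, and consequently so is each function $n^{-1}\log Z_n$. Since $Z_1$ is bounded on $T$, part (i) shows that $\log\varrho_p(\mathsf{S}_\tau)$ is a uniform limit of lower semi-continuous functions. It is therefore lower semi-continuous. \qed

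\end{document}
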